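# Global weak solutions of the polyharmonic map heat flow in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the gradient flow of $\frac12\int|\nabla^s m|^2$, $s\ge2$, among maps into a closed manifold, together with its variants of Landau–Lifshitz–Gilbert type. For large data and general targets, global weak solutions have been constructed in dimensions $n\le 2s$ and, in the biharmonic case $s=2$, for $n\le8$. We prove that they exist for every order, every dimension, every closed target, and all initial data of finite energy. The proof is constructive: each timestep consists of one linear problem for the velocity and one pointwise projection. To identify the limit, we prove a weak compactness theorem which needs no monotonicity formula for the maps and only an $L^2$ bound for their velocity.

## 1. Introduction

Energies with higher derivatives are natural for manifold-valued fields once the Dirichlet energy becomes too weak to control them. The basic examples are the extrinsic polyharmonic energies $\frac12\int|\nabla^s m|^2$, and the first question about their gradient flows is whether solutions exist for all times. For $s=1$, Chen & Struwe [CS] answered it in every dimension and for every closed target. Their proof rests on a Bochner inequality and a parabolic monotonicity formula. Neither is available for $s\ge2$.

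For $n\le2s$, the flow is understood through the works of Lamm [La], Wang [W1], and Gastel [G]. In higher dimensions, global solutions are known for data which are small in BMO [W2, HW]. For round spheres, the equation has a divergence form which is stable under weak convergence. The closest result for large data is due to Moser [M], who constructs weak solutions of a biharmonic map heat flow for $n\le8$. To our knowledge, existence for general targets has remained open for $s=2$, $n\ge9$, and for $s\ge3$, $n>2s$.

There are two obstructions. First, an $L^2$ bound for the velocity is supercritical on time slices if $n>4s$. Second, the elliptic monotonicity formula of Chang, Wang & Yang [CWY] is specific to $s=2$, and its extension to $s=3$ by Blatt [Bl] covers a bounded range of dimensions.

Our approach goes back to the integrator of Alouges [A] for the Landau–Lifshitz–Gilbert equation (LLG), which Baňas, Page, Praetorius & Rochat [BPPR] turned into an existence proof for LLG with magnetostriction. One reads the equation as a linear problem for the velocity, treats only the leading term implicitly, and projects the update. Testing with the velocity bounds the energy, and the projection provides the $L^\infty$ bound which controls the nonlinear terms. For $s\ge2$, this bound replaces the missing maximum principle. The results of this work are as follows.

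- We prove global existence of weak solutions for all $s\ge2$, all $n$, and all closed targets. The domain may be any open subset of $\mathbb R^n$ or of a flat torus.
- We allow non-symmetric mobilities, and hence the gyromagnetic term of LLG.
- The solutions are limits of a linear time-stepping scheme which is stable for every timestep size.
- We prove that weak limits of penalized polyharmonic maps with bounded energy and $L^2$-bounded right-hand side solve the constrained equation (Proposition 14).

Several further ideas are borrowed. Projecting after an unconstrained linear step is the method of E & Wang [EW]; see [Pr, LY] for its relation to penalization. The analysis on time slices follows the spirit of [M], the use of defect measures follows Lin [Li] and Ambrosio & Soner [AS], and the pointwise estimates use Hedberg's method [H]. The main new ingredient is Proposition 13, where a descent through scales at minimal density replaces the monotonicity formula.

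**Outline.** Section 2 states the problem and the notion of weak solution. Section 3 collects notation and quoted results. The integrator is given in Section 4. Section 5 contains the main result (Theorem 4) and its proof.

## 2. Model Problem

Let $s\ge2$ be an integer. Let $\Omega$ be an open subset of $\mathbb R^n/\Gamma$, where $\Gamma\subset\mathbb R^n$ is a discrete, possibly trivial, subgroup. Let $N\subset\mathbb R^L$ be a smooth compact submanifold without boundary, and let $P(y)$ be the orthogonal projection onto $T_yN$. The mobility is a smooth family of linear maps $A(y):T_yN\to T_yN$ with $A(y)\xi\cdot\xi\ge\alpha|\xi|^2$ for some $\alpha>0$. We seek $m:\Omega\times[0,\infty)\to N$ with
$$A(m)m_t+P(m)(-\Delta)^sm=0,\qquad m(0)=m^0,\tag{2.1}$$
and with the clamped boundary values of $m^0$. We assume only that $m^0\in H^s_{\rm loc}(\Omega;N)$ and
$$E(m^0):=\tfrac12\int_\Omega|\nabla^sm^0|^2<\infty .$$
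For $A=I$, (2.1) is the extrinsic polyharmonic map heat flow. For $N=\mathbb S^2$ and $A(y)\xi=\alpha\xi+y\times\xi$, it is LLG for the energy $E$.

**Definition 1.** A map $m$ is a global weak solution of (2.1) if

1. $m_t\in L^2(\Omega\times(0,\infty))$ and $m(0)=m^0$, and for every $t$ we have $m(t)-m^0\in H^s_0(\Omega)$ and $m(t)\in N$ a.e.;
2. for all $\varphi\in C_c^\infty(\Omega\times(0,\infty);\mathbb R^L)$,
$$\int_0^\infty\!\!\int_\Omega A(m)m_t\cdot\varphi+\nabla^sm\cdot\nabla^s\big(P(m)\varphi\big)=0;\tag{2.2}$$
3. for every $t>0$,
$$E(m(t))+\int_0^t\!\!\int_\Omega A(m)m_t\cdot m_t\le E(m^0).\tag{2.3}$$

The integral in (2.2) is defined because $H^s\cap L^\infty$ is locally an algebra and is stable under smooth compositions.

## 3. Preliminaries

We write $t_\ell=\ell k$ for the timesteps, $d_tu^{\ell+1}=(u^{\ell+1}-u^\ell)/k$, and $(\cdot,\cdot)$ for the $L^2(\Omega)$ product. The mean of $g$ over $B_r(x)$ is $[g]_{x,r}$. The Hardy–Littlewood maximal operator is $\mathcal M$, and $I_bg=|\cdot|^{b-n}*g$. Unless stated otherwise, the constants in $\lesssim$ depend only on $n,s,N,A$.

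**The projection.** Let $N_\delta$ be the open $\delta$-neighborhood of $N$. Fix $\delta$ such that the nearest point projection $\pi$ is smooth on $N_{4\delta}$. Let $\chi$ be smooth, concave and nondecreasing, with $\chi(t)=t$ for $t\le\delta^2/2$ and $\chi$ constant for $t\ge2\delta^2$. Let $F_1$ be a mollification of $\frac12\operatorname{dist}^2(\cdot,B_R)$, with $R$ so large that $F_1=0$ on $N_{4\delta}$. Put
$$F=\chi\big(\tfrac12\operatorname{dist}^2(\cdot,N)\big)+F_1,\qquad \Pi={\rm id}-\nabla F .$$
The map $\Pi$ is smooth, bounded and Lipschitz, and it equals $\pi$ on $N_\delta$. In particular, $D\Pi=P$ on $N$. Since $|y|^2-\operatorname{dist}^2(y,X)$ is convex for every set $X$, we have $D^2F\le I$. Together with $F\ge0$, this gives $|\nabla F|^2\le2F$, so $\sqrt F$ is Lipschitz. Moreover,
$$|\nabla F|^2=2F\ \text{ and }\ D\Pi\,\nabla F=0\ \text{ on }N_\delta,\qquad F\ge\delta^2/2\ \text{ off }N_\delta.\tag{3.1}$$

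We extend $A$ to $\mathbb R^L$ as $\alpha I+\vartheta(y)\,(A(\pi y)-\alpha I)P(\pi y)$, where $\vartheta\in C_c^\infty(N_\delta;[0,1])$ equals $1$ on $N$. For all $y,\xi\in\mathbb R^L$, we then have
$$A(y)\xi\cdot\xi\ge\alpha|\xi|^2,\qquad A(y)\nabla F(y)=\alpha\nabla F(y).\tag{3.2}$$

**Interpolation.** If $|u|\le M$, the Gagliardo–Nirenberg and Poincaré inequalities give
$$\sum_{l=1}^s\int_{B_1}|\nabla^lu|^{2s/l}\le C_M\int_{B_1}|\nabla^su|^2+|\nabla u|^2.\tag{3.3}$$
For $1\le l<s$, almost every $x$, and all $\rho>0$, Sobolev's integral representation gives
$$|\nabla^lu(x)|\lesssim\rho^{1-l}\big[|\nabla u|\big]_{x,\rho}+\rho^{s-l}\sup_{\rho'\le\rho}\big[|\nabla^su|\big]_{x,\rho'}.\tag{3.4}$$

**Kernels.** Let $n>2s$ and $\kappa\ge0$. Let $\Gamma_\kappa$ be the fundamental solution of $(-\Delta)^s+\kappa^{2s}$, and let $K$ stand for $\nabla^s\Gamma_\kappa$ or $\kappa^s\Gamma_\kappa$. By scaling and the kernel estimates for symbols [St, Ch. VI],
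$$|\nabla^iK(x)|\le C_i|x|^{s-i-n}\qquad(x\neq0,\ i\ge0).\tag{3.5}$$
For $i<s$, the distribution $\nabla^iK$ is a locally integrable function. By Mikhlin's theorem, convolution with $\nabla^sK$ is bounded on $L^p$ for $1<p<\infty$. All these bounds are uniform in $\kappa$.

**Varifolds.** Let $\omega_d$ be the volume of the unit ball of $\mathbb R^d$. By Preiss' theorem [P], a Radon measure $\mu$ is $d$-rectifiable if $\lim_{r\to0}r^{-d}\mu(B_r(x))$ exists in $(0,\infty)$ for $\mu$-a.e. $x$.

Let $\mathcal V(O)$ be the class of weight measures of stationary rectifiable $d$-varifolds in an open set $O$ whose density is at least $1$ on their support. We use the following consequences of the monotonicity identity and of Allard's compactness and regularity theorems [Al, Si].

- **(V1)** If $\mu\in\mathcal V(O)$, $x\in\operatorname{spt}\mu$ and $B_r(x)\subset O$, then $\mu(B_r(x))\ge\omega_dr^d$. In case of equality, $\mu$ agrees in $B_r(x)$ with $\mathcal H^d$ on a $d$-plane through $x$.
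- **(V2)** A sequence in $\mathcal V(O)$ with locally bounded masses has a subsequence which converges to an element of $\mathcal V(O)$, and the supports converge locally. If the limit is a plane of multiplicity one, the supports are eventually, locally, $C^1$ graphs over this plane.

## 4. Algorithm

The following scheme consists of the two magnetization steps of [A, BPPR] with implicit leading term. We make one change. For $s\ge2$, projecting a tangential update need not decrease $E$. We therefore do not restrict the velocity to the tangent space, and its normal part takes the role of the Lagrange multiplier.

**Algorithm 2.** Input: $m^0$ and $k>0$. Put $u^0=m^0$. For $\ell=0,1,2,\dots$:

1. Find $v^\ell\in L^2(\Omega;\mathbb R^L)$ such that $u^{\ell+1}:=m^\ell+kv^\ell\in m^0+H_0^s(\Omega)$ and
$$\big(A(u^\ell)v^\ell,\varphi\big)=-\big(\nabla^s(m^\ell+kv^\ell),\nabla^s\varphi\big)\quad\text{for all }\varphi\in H^s_0(\Omega;\mathbb R^L).\tag{4.1}$$
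2. Put $m^{\ell+1}=\Pi(m^\ell+kv^\ell)$.

**Lemma 3.** *Each step of Algorithm 2 has a unique solution. We have $|m^\ell|\le\sup|\Pi|$ and $u^{\ell+1}\in H^{2s}_{\rm loc}(\Omega)$. With $\varepsilon^{2s}=k/\alpha$,*
$$A(u^\ell)d_tu^{\ell+1}+(-\Delta)^su^{\ell+1}+\varepsilon^{-2s}\nabla F(u^\ell)=0.\tag{4.2}$$

*Proof.* Inductively, $m^\ell-m^0=\Pi(u^\ell)-\Pi(m^0)\in L^2(\Omega)$. By (3.2), the Lax–Milgram lemma applies to the unknown $u^{\ell+1}-m^0\in H^s_0(\Omega)$. Interior regularity gives $u^{\ell+1}\in H^{2s}_{\rm loc}$. Finally, $v^\ell=d_tu^{\ell+1}+\nabla F(u^\ell)/k$, so (3.2) yields (4.2). ∎

## 5. Main Theorem

For $t\in[t_\ell,t_{\ell+1})$, put $u_k^-(t)=u^\ell$, $u_k^+(t)=u^{\ell+1}$, $m_k(t)=m^{\ell+1}$ and $\dot u_k(t)=d_tu^{\ell+1}$.

**Theorem 4.** *Let $n\ge1$ and $s\ge2$, and let $\Omega,N,A,m^0$ be as in Section 2. Every sequence $k\to0$ has a subsequence such that, for all $t\ge0$,*
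$$u_k^+(t)\rightharpoonup m(t)\ \text{ in }H^s_{\rm loc}(\Omega),\qquad m_k(t)\to m(t)\ \text{ in }L^2_{\rm loc}(\Omega),$$
*where $m$ is a global weak solution of (2.1). In particular, global weak solutions exist.*

If $n\le2s$, we replace $\Omega$ by its product with a flat torus. By uniqueness, the iterates do not depend on the additional variables. We may thus assume from now on that
$$d:=n-2s\ge1.$$

The argument has three parts:

(i) uniform bounds for the iterates (Lemmas 5 and 6);

(ii) extraction of a limit (Lemma 7);

(iii) verification of (2.2), which rests on a compactness theorem for time slices (Lemma 8 to Proposition 14).

### 5.1. Bounds and subsequences

Put $E_\varepsilon(u)=E(u)+\varepsilon^{-2s}\int_\Omega F(u)$ and
$$Q^\ell=2\int_0^1(1-\sigma)D^2F\big(u^\ell+\sigma(u^{\ell+1}-u^\ell)\big)\,d\sigma\le I.$$

**Lemma 5.** *For all $j\ge1$,*
$$E_\varepsilon(u^j)+k\sum_{\ell<j}\Big(\big(A(u^\ell)-\tfrac\alpha2Q^\ell\big)d_tu^{\ell+1},d_tu^{\ell+1}\Big)\le E(m^0).\tag{5.1}$$
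*In particular, $\frac\alpha2\|\dot u_k\|^2_{L^2(\Omega\times(0,\infty))}\le E(m^0)$.*

*Proof.* Test (4.2) with $u^{\ell+1}-u^\ell$. Use the convexity of $E$ and Taylor's formula
$$\nabla F(u^\ell)\cdot(u^{\ell+1}-u^\ell)=F(u^{\ell+1})-F(u^\ell)-\tfrac{k^2}2Q^\ell d_tu^{\ell+1}\cdot d_tu^{\ell+1}.$$
Summation gives (5.1), since $F(m^0)=0$ and $\varepsilon^{-2s}k=\alpha$. ∎

It follows that $u_k^\pm(t)-m^0$ is bounded in $H_0^s(\Omega)$ on bounded time intervals. Next, we exploit the projection step.

**Lemma 6.** *There is $M=M(n,s,N,A)$ such that, for every compact $X\subset\Omega$ and $T>0$, we have $|u_k^+|\le M$ on $X\times[0,T]$ for all small $k$.*

*Proof.* Let $x_0\in X$. Multiply $u^{\ell+1}$ by a cutoff which equals $1$ on a ball $B_{\rho}(x_0)$ of fixed radius, and dilate about $x_0$ by the factor $k^{-1/2s}$. By (4.1), the resulting function $\tilde u$ solves
$$\tilde A\tilde u+(-\Delta)^s\tilde u=b+R\quad\text{in }\mathbb R^n.$$
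Here, $\tilde A$ is bounded with $\tilde A\xi\cdot\xi\ge\alpha|\xi|^2$, and $|b|\lesssim\sup|\Pi|$. The commutator $R$ vanishes for $|x|<\rho k^{-1/2s}$, and $\|R\|_{H^{-s}}$ grows at most like a power of $1/k$.

Let $\omega=\exp(-\gamma\sqrt{1+|x|^2})$ with $0<\gamma\le1$. Testing with $\omega^2\tilde u$ gives
$$\alpha\|\omega\tilde u\|_{L^2}^2+\|\nabla^s(\omega\tilde u)\|^2_{L^2}\le C\gamma\|\omega\tilde u\|_{H^s}^2+\big(C\|\omega\|_{L^2}+o(1)\big)\|\omega\tilde u\|_{H^s}$$
as $k\to0$. For a fixed small $\gamma$, we obtain $\|\tilde u\|_{H^s(B_2)}\lesssim1$. Since $|(-\Delta)^s\tilde u|\lesssim1+|\tilde u|$ in $B_2$, finitely many interior $W^{2s,p}$ estimates give $|\tilde u|\lesssim1$ in $B_1$. ∎

We regard each time slice as a solution of a static equation, with right-hand side
$$f_k:=(-\Delta)^su_k^++\varepsilon^{-2s}\nabla F(u_k^+).$$

**Lemma 7.** *Along a subsequence, the convergences in Theorem 4 hold with a map $m$ which satisfies items 1 and 3 of Definition 1. Moreover, $f_k\rightharpoonup-A(m)m_t$ in $L^2(\Omega\times(0,\infty))$.*

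*Proof.* Let $\dot u_k\rightharpoonup\dot m$ in $L^2$, and put $m(t)=m^0+\int_0^t\dot m$. For every $t$, we have $u_k^\pm(t)-m^0\rightharpoonup m(t)-m^0$ in $L^2$, and hence in $H_0^s$. The convergence is therefore strong in $L^2_{\rm loc}$. Since $\int F(u_k^+)\le\varepsilon^{2s}E(m^0)$, we get $m(t)\in N$ and $m_k-u_k^+=-\nabla F(u_k^+)\to0$ in $L^2(\Omega)$. In particular, $m_t=P(m)m_t$.

By (4.2), $f_k=(\alpha Q_k'-A(u_k^-))\dot u_k$, where $Q_k'$ is the mean of $D^2F$ over the segment $[u_k^-,u_k^+]$. The bounded matrices $Q_k'$ and $Q^\ell$ converge locally in measure to $I-P(m)$, and $A(u_k^-)$ converges to $A(m)$. This identifies the limit of $f_k$. As the quadratic forms in (5.1) are nonnegative, lower semicontinuity gives (2.3). ∎

### 5.2. Estimates on time slices

A tuple $(u,\varepsilon,f,h)$ is called *admissible* if $u\in H^{2s}_{\rm loc}(\mathbb R^n;\mathbb R^L)$, $|u|\le M$, $\varepsilon>0$, $h\in L^1_{\rm loc}(\mathbb R^n)$, and
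$$(-\Delta)^su+\varepsilon^{-2s}\nabla F(u)=f,\qquad |f|^2\le h.\tag{5.2}$$
We write $q=\nabla F(u)=u-\Pi(u)$ and
$$e=\tfrac12|\nabla^su|^2+\varepsilon^{-2s}F(u),\qquad G'=\sum_{l=1}^{s-1}|\nabla^lu|^{2s/l},\qquad G=e+G',$$
$$\Theta(x,r)=\frac1{\omega_dr^d}\int_{B_r(x)}\big(e+r^{2-2s}|\nabla u|^2\big),\qquad \Phi(x,r)=\frac{r^2}{\omega_dr^d}\int_{B_r(x)}h.$$
By (3.3),
$$\int_{B_r(x)}G\lesssim r^d\,\Theta(x,r).\tag{5.3}$$

For $r\le1$, the *rescaling* of the tuple at $(x,r)$ is
$$\big(u(x+r\,\cdot),\ \varepsilon/r,\ r^{2s}f(x+r\,\cdot),\ r^{2s+2}h(x+r\,\cdot)\big).$$
It preserves $\Theta$ and $\Phi$ and is again admissible. It even satisfies $|f|^2\le r^{2s-2}h$.

**Lemma 8.** *There are tensor fields $a_0,\dots,a_s$ with $|a_i|\lesssim G^{1-i/2s}$ and $|a_s|^2\lesssim G'$ such that, for all compactly supported $\varphi\in H^s\cap L^\infty$,*
$$\begin{aligned}\int\nabla^s\Pi(u)\cdot\nabla^s\varphi&=\int D\Pi(u)f\cdot\varphi+\sum_{i=0}^s\int a_i\cdot\nabla^i\varphi,\\ \int\nabla^sq\cdot\nabla^s\varphi+\varepsilon^{-2s}q\cdot\varphi&=\int D^2F(u)f\cdot\varphi-\sum_{i=0}^s\int a_i\cdot\nabla^i\varphi.\end{aligned}\tag{5.4}$$
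*The field $a_s$ is a continuous function of $u,\dots,\nabla^{s-1}u$.*

*Proof.* Test (5.2) with $D\Pi(u)\varphi$ and expand by Leibniz' rule. Put $a_s=\nabla^s\Pi(u)-D\Pi(u)\nabla^su$, which is a sum of products of derivatives of order less than $s$. For $i<s$, the chain rule gives $|\nabla^{s-i}D\Pi(u)|\lesssim G^{(s-i)/2s}$. By (3.1), $|D\Pi(u)\nabla F(u)|\lesssim F(u)$, and this term goes into $a_0$. This proves the first identity. The second is the difference of (5.2) and the first. ∎

We call a ball $B_a(x)$ *forced* if $\Phi(x,a)>\Theta(x,10a)$. By (5.3), a forced ball satisfies
$$\int_{B_{10a}(x)}G\lesssim a^2\int_{B_a(x)}h.\tag{5.5}$$

**Lemma 9.** *Let $\varepsilon\le1$, and suppose that no ball $B_a(x)$ with $a\le\varepsilon$ is forced. Then $\Theta(x,\rho)\lesssim(\rho/\varepsilon)\,\Theta(x,\varepsilon)$ for $\rho\le\varepsilon$. If $x$ is a Lebesgue point of $u$, then also $F(u(x))\lesssim\Theta(x,\varepsilon)$.*

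*Proof.* For $\rho\le\varepsilon/10$, equation (5.2) and $|\nabla F|^2\le2F$ give
$$\rho^{4s-n}\int_{B_\rho(x)}|(-\Delta)^su|^2\lesssim(\rho/\varepsilon)^{2s}\Theta(x,\rho)+\rho^{2s-2}\Phi(x,\rho)\lesssim(\rho/\varepsilon)^2\Theta(x,10\rho).$$
To estimate the derivatives in $\Theta$, compare $u$ with the polyharmonic function which has the same clamped data on $B_\rho(x)$. To estimate the potential, use the Lipschitz continuity of $\sqrt F$ and Poincaré's inequality. For $\gamma\le\frac12$, the result is
$$\Theta(x,\gamma\rho)\le C\big(\gamma^2+\gamma^{-n}(\rho/\varepsilon)^2\big)\Theta(x,10\rho).$$
For a fixed small $\gamma$ and all $\rho\le c\varepsilon$, the factor is at most $\gamma/10$. Iteration proves the first claim. Summing Poincaré's inequality over dyadic scales gives $|u(x)-[u]_{x,\varepsilon}|^2\lesssim\Theta(x,\varepsilon)$. Since also $F([u]_{x,\varepsilon})\lesssim\Theta(x,\varepsilon)$, the second claim follows. ∎

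Let $\eta>0$ be a small constant, which is fixed in the next proposition. We call a pair $(x,r)$ *loaded* if

- no ball $B_a(x)$ with $a\le r$ is forced, and
- $\Theta(x,a)\ge\eta$ for some $a\in[\varepsilon,r]$.

Where there are no loaded pairs, the energy has higher integrability off a set of small energy.

**Proposition 10.** *Let $\beta=1+1/n$. There is $\eta=\eta(n,s,N,A)>0$ with the following property. Let $U$ be bounded and open, $X\subset U$ compact, and $r\le1$. Assume $\varepsilon\le\rho_0:=\min\{r/2,\operatorname{dist}(X,\partial U)\}$. If no pair $(x,r)$ with $x\in U$ is loaded, then there is an open set $S$ with*
$$\int_SG\lesssim r^2\int_{U+B_r}h,\qquad \|G\|_{L^\beta(X\setminus S)}\le C_{X,U,r}\Big(\int_U\big(e+|\nabla u|^2\big)+\int_{U+B_r}h\Big).$$

*Proof.* **Step 1: setting.** Let $\mathcal B$ be the family of forced balls $B_a(y)$ with $y\in U$ and $a\le r$. For $j\ge0$, put
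$$S_j=\bigcup_{B_a(y)\in\mathcal B}B_{(1+2^{-j})a}(y),\qquad S=S_0.$$
Vitali's covering lemma and (5.5) give the first estimate.

For the second estimate, cover $X$ by finitely many balls $B_{\rho_0/2}(z)$ with $z\in X$, and rescale at $(z,\rho_0)$. We may thus assume that $B_1\subset U$, $r\ge2$ and $\varepsilon\le1$, and we have to estimate $G$ on $B_{1/2}\setminus S$. Put
$$h_0=h1_{U+B_r},\qquad W=I_1h_0,\qquad\Theta_0=\Theta(0,1),\qquad Y=\Theta_0+\|h_0\|_{L^1}.$$
By Young's inequality, $W$ and $(I_s(|f|1_{B_1}))^2$ have norm $\lesssim Y$ in $L^\beta(B_1)$.

Let $R_j=1-2^{-j-1}$ and $E_j=B_{R_j}\setminus S_j$. These sets increase with $j$. A point $x\in E_j$ is not the center of a ball in $\mathcal B$, and $(x,r)$ is not loaded. Together with Lemma 9, this gives for small $\eta$ and almost every $x\in E_j$ that
$$\sup_{a\le2}\Theta(x,a)\lesssim\eta,\qquad u(x)\in N_\delta.\tag{5.6}$$
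If $E_0$ is a null set, there is nothing to prove. Otherwise, (5.6) shows $\Theta_0\lesssim1$.

Let $\zeta_j\in C_c^\infty(B_{R_{j+1}};[0,1])$ be a standard cutoff which equals $1$ within distance $2^{-j-3}$ of $B_{R_j}$. Put $H_j=\mathcal M(\zeta_jG)$. Below, $b$ denotes a sufficiently large exponent which depends only on $n$ and $s$.

**Step 2: pointwise bounds.** Let $x\in E_j$ and $\rho_*=(\eta/H_j(x))^{1/2s}$. Apply (3.4) with $\rho=\min\{\rho_*,2^{-j-3}\}$. Bound its first term by (5.6) if $\rho=\rho_*$, and by means of $\Theta_0$ otherwise. This gives
$$G'(x)\lesssim\eta^{1/s}H_j(x)+2^{bj}\Theta_0.\tag{5.7}$$
By (5.3) and (5.6), $[\zeta_jG]_{x,\rho}\lesssim\min\{H_j(x),\eta\rho^{-2s}\}$ for all $\rho>0$. For $i<s$, we split the following integral at $\rho_*$ and get
$$I_{s-i}(\zeta_j|a_i|)(x)\lesssim\int_0^\infty\rho^{s-i}\min\{H_j(x),\eta\rho^{-2s}\}^{1-i/2s}\frac{d\rho}\rho\lesssim\big(\eta^{1/s}H_j(x)\big)^{1/2}.\tag{5.8}$$

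Now use (5.4) to represent $\zeta_j(\Pi(u)-[\Pi(u)]_{0,1})$ by $\Gamma_0$, and $\zeta_jq$ by $\Gamma_{1/\varepsilon}$. The terms which contain derivatives of $\zeta_j$ are supported at distance at least $2^{-j-3}$ from $x$. The functions $\Pi(u)-[\Pi(u)]_{0,1}$, $q$ and $a_i$ have norm $\lesssim\Theta_0^{1/2}$ in $L^1(B_1)$. We move all derivatives in these terms onto the kernels and apply (3.5).

By (5.6) and (3.1), $e\lesssim|\nabla^s\Pi(u)|^2+|\nabla^sq|^2+\varepsilon^{-2s}|q|^2$ at $x$. With (5.7) and (5.8), we arrive at
$$G\lesssim\eta^{1/s}H_j+|\mathcal T(\zeta_ja_s)|^2+\big(I_s(|f|1_{B_1})\big)^2+2^{bj}\Theta_0\quad\text{a.e. on }E_j.\tag{5.9}$$
Here, $\mathcal T$ collects the convolutions with the kernels $\nabla^sK$.

**Step 3: the forced balls.** Let $x\in E_j$ and $\rho>0$. Suppose that one of the balls $B_{(1+2^{-j-1})a}(y)$ which make up $S_{j+1}$ meets $B_\rho(x)$. Since $x\notin S_j$, we have $a\le2^{j+1}\rho$, and hence $B_a(y)\subset B_R(x)$ with $R=2^{j+3}\rho$. Vitali's lemma and (5.5) yield
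$$[G1_{S_{j+1}}]_{x,\rho}\lesssim\rho^{-n}R^2\int_{B_R(x)}h_0\lesssim2^{bj}\rho\,W(x).$$
Recall that $|a_s|^2\lesssim G$ and $|\nabla^sK(z)|\lesssim|z|^{-n}$. Summing over dyadic $\rho\le2$, we find
$$\mathcal M(\zeta_jG1_{S_{j+1}})+|\mathcal T(\zeta_ja_s1_{S_{j+1}})|^2\lesssim2^{bj}W\quad\text{a.e. on }E_j.\tag{5.10}$$
The use of the kernel bound is justified by exhausting the open set $S_{j+1}$ with compact sets.

**Step 4: iteration.** Put $Z_j=\|G\|_{L^\beta(E_j)}$ and $Z_j'=\|G'\|_{L^\beta(E_j)}$. The support of $\zeta_j$ lies in $E_{j+1}\cup S_{j+1}$. On the first part, we use the boundedness of $\mathcal M$ on $L^\beta$ and of $\mathcal T$ on $L^{2\beta}$. On the second part, we use (5.10). Then (5.7) and (5.9) give
$$Z_j'\lesssim\eta^{1/s}Z_{j+1}+2^{bj}Y,\qquad Z_j\lesssim\eta^{1/s}Z_{j+1}+Z'_{j+1}+2^{bj}Y.$$
Hence $Z_j\le C\eta^{1/s}Z_{j+2}+C2^{bj}Y$. The sequence $Z_j$ is bounded, since $u\in H^{2s}_{\rm loc}\cap L^\infty$ implies $G\in L^2_{\rm loc}$. Choose $\eta$ with $C\eta^{1/s}\le2^{-2b-1}$. Iteration then gives $Z_0\lesssim Y$. ∎

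### 5.3. Defect measures

Let $O$ be open and connected. Consider admissible tuples with $\varepsilon_j\to0$, and numbers $\lambda_j\in(0,1]$, such that
$$\lambda_j^{-1}\big(e_j+|\nabla u_j|^2+h_j\big)\ \text{ is bounded in }L^1_{\rm loc}(O).\tag{5.11}$$
By (5.3), so is $\lambda_j^{-1}G_j$. We need two cases:

- **(A)** $\lambda_j=1$. Here we put $c_j=0$.
- **(B)** $\lambda_j\to0$ and $\lambda_j^{-1/2}f_j\to0$ in $L^2_{\rm loc}(O)$. Here $c_j$ is the mean of $u_j$ over a fixed ball compactly contained in $O$.

Along a subsequence, $w_j:=\lambda_j^{-1/2}(u_j-c_j)\rightharpoonup w$ in $H^s_{\rm loc}(O)$ and, as Radon measures,
$$\tfrac12|\nabla^s(w_j-w)|^2+\lambda_j^{-1}\varepsilon_j^{-2s}F(u_j)\rightharpoonup\mu,\qquad\lambda_j^{-1}h_j\rightharpoonup\nu.$$
Then $\lambda_j^{-1}e_j\rightharpoonup\frac12|\nabla^sw|^2+\mu$. Put
$$D(x,r)=\frac1{\omega_dr^d}\Big((\mu+r^2\nu)\big(\overline{B_r(x)}\big)+\int_{B_r(x)}\big(\tfrac12|\nabla^sw|^2+r^{2-2s}|\nabla w|^2\big)\Big).$$

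**Lemma 11.**

(a) *In case (B), $(-\Delta)^sw=0$. In particular, $w$ is smooth.*

(b) *Let $U$ be open, $r\le1$, and $U+B_r\Subset O$. Suppose that, for infinitely many $j$, no pair $(x,r)$ with $x\in U$ is loaded. Then $\mu(U)\lesssim r^2\nu(\overline{U+B_r})$.*

(c) *Suppose that there are $c_0,r_0>0$ such that $(\Theta_j+\Phi_j)(x,r)\ge c_0\lambda_j$ for all loaded pairs with $r\le r_0$. Then, for $\mu$-a.e. $x$, we have $D(x,r)\ge c_0$ for all small dyadic $r$.*

(d) *If the hypothesis of (c) holds with $c_0=1$ in case (B), then $\mu\in\mathcal V(O)$.*

*Proof.* We suppress the index $j$ on the fields $a_i$. Since $|q_j|^2\le2F(u_j)$ and $\varepsilon_j\to0$, we have $\lambda_j^{-1/2}q_j\to0$ in $L^2_{\rm loc}$.

(a) For $i<s$, the local $L^1$ norm of $a_i$ is $O(\lambda_j^{1-i/2s})=o(\lambda_j^{1/2})$. Moreover,
$$\lambda_j^{-1}|a_s|^2\lesssim\sum_{l<s}\lambda_j^{s/l-1}|\nabla^lw_j|^{2s/l}$$
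is bounded in $L^1_{\rm loc}$ and tends to zero in measure. Thus $\lambda_j^{-1/2}a_s\to0$ in $L^1_{\rm loc}$. Divide the first identity of (5.4) by $\lambda_j^{1/2}$ and pass to the limit.

(b) Let $\varphi\in C_c^\infty(U;[0,1])$. Put
$$p_j=\Pi(u_j)-c_j-\lambda_j^{1/2}w,\qquad g_j=p_j-q_j,\qquad G_*=\sum_{l=1}^s|\nabla^lw|^{2s/l}\in L^1_{\rm loc}.$$
Both $\lambda_j^{-1/2}p_j$ and $\lambda_j^{-1/2}q_j$ tend to zero weakly in $H^s_{\rm loc}$. On $\operatorname{spt}\varphi$ and for large $j$, we have $|\nabla^ig_j|\lesssim(G_j+\lambda_jG_*)^{i/2s}$ for $0\le i\le s$. Test the two identities in (5.4) with $\varphi p_j$ and $\varphi q_j$, respectively, and add. This gives
$$\lambda_j^{-1}\!\int\varphi\big(|\nabla^sp_j|^2+|\nabla^sq_j|^2+\varepsilon_j^{-2s}|q_j|^2\big)=\lambda_j^{-1}\sum_{i=0}^s\int\varphi\,a_i\cdot\nabla^ig_j+o(1).\tag{5.12}$$
To see that the terms with derivatives of $\varphi$ on the right vanish in the limit, let $l<i$. Then $\lambda_j^{-1}|\nabla^lg_j|^{2s/i}\to0$ in $L^1_{\rm loc}$, by interpolation between the exponents $2$ and $2s/l$. Hölder's inequality concludes.

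The fields $\lambda_j^{-1/2}a_s$ converge in measure to a field $\bar a$ with $|\bar a|^2\lesssim G_*$, where $\bar a=0$ in case (B). By weak convergence, we may replace $a_s$ by $a_s-\lambda_j^{1/2}\bar a$ in (5.12). After that, each integrand on the right, including the factor $\lambda_j^{-1}$, tends to zero in measure and is bounded by $C(\lambda_j^{-1}G_j+G_*)$. The constant $C$ does not depend on $\varphi$.

The same holds for $\lambda_j^{-1}\varepsilon_j^{-2s}F(u_j)1_{\{u_j\notin N_\delta\}}$, and $2F(u_j)=|q_j|^2$ wherever $u_j\in N_\delta$. Since $\lambda_j^{1/2}(w_j-w)=p_j+q_j$, we obtain
$$\int\varphi\,d\mu\le\liminf_j\int_{\operatorname{spt}\varphi}\psi_j,\qquad0\le\psi_j\le C(\lambda_j^{-1}G_j+G_*),\qquad\psi_j\to0\text{ in measure}.$$

Apply Proposition 10 with $X=\operatorname{spt}\varphi$. Off the sets $S$, the functions $\lambda_j^{-1}G_j$ are bounded in $L^\beta(X)$ and hence equi-integrable. In the limit, only $C\lambda_j^{-1}\int_SG_j$ can contribute. This proves (b).

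(c) Fix an open set $O'\Subset O$. For small $r$, the set $U_r=\{x\in O':D(x,r)<c_0\}$ is open. If $x_j\to x$, then $\limsup_j\lambda_j^{-1}(\Theta_j+\Phi_j)(x_j,r)\le D(x,r)$. Therefore (b) applies to each open $U\Subset U_r$, and $\mu(U_r)\le C_{O'}r^2$. The Borel–Cantelli lemma proves the claim.

(d) Test (5.2) with $V\cdot\nabla u_j$, where $V\in C_c^\infty(O;\mathbb R^n)$. We get
$$\int e_j\operatorname{div}V-s\sum_{a,b}\partial_aV^b\,\partial_a\nabla^{s-1}u_j\cdot\partial_b\nabla^{s-1}u_j=\mathcal R(u_j)-\int f_j\cdot(V\cdot\nabla u_j).$$
Here, $\mathcal R(u_j)$ is a sum of integrals which are bilinear in $\nabla^su_j$ and $\nabla^lu_j$, $1\le l<s$. By (a), the same identity without $F$ and $f$ holds for $w$. Divide by $\lambda_j$, pass to the limit, and subtract. This gives
$$\int(I-2s\,\Xi):\nabla V\,d\mu=0,\qquad\Xi=\Xi^T\ge0,\quad\operatorname{tr}\Xi\le1,\tag{5.13}$$
where $2\Xi_{ab}\mu$ is a weak limit of $\partial_a\nabla^{s-1}(w_j-w)\cdot\partial_b\nabla^{s-1}(w_j-w)$.

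The matrix $I-2s\Xi$ is at most $I$ and has trace at least $d$. Radial fields $V$ therefore show that $r^{-d}\mu(B_r(x))$ is nondecreasing in $r$. In particular, the density of $\mu$ exists, is finite, and is upper semicontinuous.

For $\mu$-a.e. $x$, the quotient $\nu(\overline{B_r(x)})/\mu(\overline{B_r(x)})$ stays bounded as $r\to0$. Since $w$ is smooth, $D(x,r)$ then tends to the density of $\mu$ at $x$. By (c), this density is at least $1$ almost everywhere, and hence on all of $\operatorname{spt}\mu$.

By Preiss' theorem, $\mu$ is rectifiable. As in [AS], we blow up (5.13) at a Lebesgue point of $\Xi$ at which $\mu$ has a tangent plane. This shows that $I-2s\Xi$ annihilates the normal space. Being at most $I$ and of trace at least $d$, it is the projection onto the tangent plane. So (5.13) is the stationarity condition. ∎

### 5.4. A lower bound for the energy of loaded pairs

Lemma 11 provides monotonicity for the defect measure only. For the maps themselves, the errors could add up over a growing number of scales. To prevent this, we use a weight which passes from one scale to the next without any error.

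Write $y=(y',y'')\in\mathbb R^d\times\mathbb R^{2s}$, and let $C=\{|y'|<1,\ |y''|<2\}$. Fix $\theta\in(0,\frac14)$ such that every polynomial map $w$ of degree less than $s$ satisfies
$$\theta^{2-n}\int_{B_{\theta/2}(x)}|\nabla w|^2\le\tfrac12\int_{B_{1/2}}|\nabla w|^2\qquad\text{for all }x\in C.\tag{5.14}$$
Let $\varrho$ be the probability density of $\sum_{i\ge0}\theta^i\xi_i$, where the $\xi_i$ are independent and uniformly distributed in $\{|\xi|<1-\theta\}\subset\mathbb R^d$. Then
$$\varrho(y')=\frac1{\omega_d(1-\theta)^d}\int_{|\xi|<1-\theta}\theta^{-d}\varrho\Big(\frac{y'-\xi}\theta\Big)d\xi.\tag{5.15}$$
Convolution preserves the class of radially nonincreasing functions. Hence $\varrho(y')=\varrho_0(|y'|)$, where $\varrho_0$ is continuous, nonincreasing, and positive exactly on $[0,1)$.

**Lemma 12.** *There is $\delta_0\in(0,\frac14)$ with the following property. If $\mu\in\mathcal V(C)$ satisfies $\int\varrho(y')\,d\mu\le1$ and $\operatorname{spt}\mu\cap\overline{B_{\delta_0}}\ne\emptyset$, then $\mu$ is $\mathcal H^d$ restricted to a disc $\{|y'|<1,\ y''=b\}$ with $|b|\le\frac12$.*

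*Proof.* Assume first that $\operatorname{spt}\mu$ contains a point $z=(0,b)$ with $|b|\le\frac12$. By (V1) and the layer cake formula,
$$1\ge\int_C\varrho_0(|y'|)\,d\mu\ge\int_{B_1(z)}\varrho_0(|y-z|)\,d\mu\ge\int_{\mathbb R^d}\varrho=1.$$
Thus $\mu(B_r(z))=\omega_dr^d$ for radii arbitrarily close to $1$, and $\mu$ is a flat disc in $B_1(z)$. On this disc, $\varrho_0(|y'|)=\varrho_0(|y-z|)$. Letting $|y-z|\to1$, we see that the disc is parallel to $\mathbb R^d\times\{0\}$. No mass is left for the rest of $C$.

If the lemma fails, there are therefore measures $\mu_i\in\mathcal V(C)$ with $\int\varrho\,d\mu_i\le1$ whose supports approach $0$ but contain no such point $z$. By (V2) and the first case, a subsequence converges to the disc $\{|y'|<1,\ y''=0\}$ with multiplicity one. By (V2) again, the supports are eventually graphs near $0$. They then do contain such a point, a contradiction. ∎

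**Proposition 13.** *There is $\tau=\tau(n,s,N,A)>0$ such that, for every admissible tuple and every loaded pair $(x,r)$ with $r\le\tau$,*
$$\Theta(x,r)+\Phi(x,r)\ge\tau.$$

*Proof.* Otherwise, there are admissible tuples with
$$\lambda_j:=\inf\big\{(\Theta_j+\Phi_j)(x,r):(x,r)\text{ loaded},\ r\le1/j\big\}<1/j.$$
Since $\Theta(x,r)\ge(a/r)^n\Theta(x,a)$ for $a\le r$, we have $\lambda_j\ge\eta\varepsilon_j^n>0$.

**Step 1: blow-ups.** Rescale the tuples at arbitrary pairs $(x_j,r_j)$ with $r_j\le1/j$. Suppose that the rescaled tuples satisfy (5.11) in some $O$. Suppose also that they have loaded pairs $(y_j,\frac14)$ with $y_j\to y$ and $\overline{B_{1/4}(y)}\subset O$. We claim that we are in case (B), that $\mu\in\mathcal V(O)$, and that $y\in\operatorname{spt}\mu$.

Since $\Theta_j(y_j,\frac14)=O(\lambda_j)$, the radii $a_j$ in the definition of a loaded pair tend to zero. Hence so do the rescaled parameters $\varepsilon_j\le a_j$. As $|f_j|^2\le r_j^{2s-2}h_j$, we are in case (B). By the definition of $\lambda_j$, Lemma 11(d) applies.

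For each fixed $\rho\le\frac14$, the pair $(y_j,\rho)$ is loaded for large $j$. Therefore,
$$\lambda_j\le(\Theta_j+\Phi_j)(y_j,\rho)\lesssim\Theta_j(y_j,10\rho).$$
If $y\notin\operatorname{spt}\mu$, the smoothness of $w$ gives $\limsup_j\lambda_j^{-1}\Theta_j(y_j,10\rho)=O(\rho^2)$ as $\rho\to0$. This is impossible, and the claim follows.

**Step 2: the first scale.** Choose loaded pairs $(x_j,r_j)$ with $r_j\le1/j$ and $(\Theta_j+\Phi_j)(x_j,r_j)\le(1+1/j)\lambda_j$, and rescale there. As above, $a_j\to0$, so $(0,\frac14)$ is loaded for large $j$. Step 1 applies with $O=B_1$ and $y=0$. Moreover,
$$\mu(B_1)+\nu(B_1)+\int_{B_1}\big(\tfrac12|\nabla^sw|^2+|\nabla w|^2\big)\le\omega_d.$$
By (V1), $w$ is constant, $\nu=0$, and $\mu$ is a flat disc through $0$. After a rotation, this disc lies in $\mathbb R^d\times\{0\}$.

For the original tuples, define the scale-invariant quantity
$$\mathcal E_j(x,r)=r^{-d}\int_{x+rC}\varrho\Big(\frac{y'-x'}r\Big)\big(e_j+r^2h_j\big)\,dy,$$
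and put $\Lambda_j=\mathcal E_j(x_j,r_j/4)$. The description of the limit shows that $\Lambda_j/\lambda_j\to1$. We call a pair $(x,r)$ with $r\le1/j$ *critical* for the $j$-th tuple if

1. $\mathcal E_j(x,r)\le\Lambda_j$,
2. $r^{2-n}\int_{B_{r/2}(x)}|\nabla u_j|^2\le\lambda_j$,
3. $(y,r/4)$ is loaded for some $y\in B_{\delta_0r}(x)$.

For large $j$, the pair $(x_j,r_j/4)$ is critical. Indeed, item 2 holds since $\nabla w_j\to0$ in $L^2_{\rm loc}(B_1)$, and item 3 holds with $y=x_j$.

**Step 3: descent.** By item 3, critical pairs have $r\ge4\varepsilon_j$. For each large $j$, we can therefore choose a critical pair $(\hat x_j,\hat r_j)$ such that no pair of radius $\theta\hat r_j$ is critical. Rescale at $(\hat x_j,\hat r_j)$.

Item 1 bounds $\lambda_j^{-1}(e_j+h_j)$ in $L^1_{\rm loc}(C)$. Item 2 and Poincaré's inequality then bound $\lambda_j^{-1}|\nabla u_j|^2$. By item 3, Step 1 applies with $O=C$, and $\operatorname{spt}\mu$ meets $\overline{B_{\delta_0}}$. Furthermore,
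$$\int_C\varrho(y')\,d\big(\mu+\nu+\tfrac12|\nabla^sw|^2dy\big)\le1.$$
By Lemma 12, $\mu$ is a disc $\{|y'|<1,\ y''=b\}$ with $|b|\le\frac12$. This disc alone contributes $1$. Hence $\nu=0$, and $w$ is a polynomial of degree less than $s$.

By (5.15), the mean of $\mathcal E_j((\xi,b),\theta)$ over $|\xi|<1-\theta$ is at most $\mathcal E_j(0,1)\le\Lambda_j$. So there are points $z_j=(\xi_j,b)$ with $|\xi_j|<1-\theta$ for which $(z_j,\theta)$ satisfies item 1. Along a subsequence, $z_j\to z\in\operatorname{spt}\mu$, and $\overline{B_{\theta/2}(z)}\subset C$.

Item 2 holds for $(z_j,\theta)$ and large $j$, by (5.14) and the strong convergence of $\nabla w_j$ in $L^2_{\rm loc}(C)$. If item 3 failed for infinitely many $j$, then Lemma 11(b) with $U=B_{\delta_0\theta/2}(z)$, $r=\theta/4$ and $\nu=0$ would give $\mu(U)=0$. This is false.

Thus $(z_j,\theta)$ is critical for large $j$, contrary to the choice of $\hat r_j$. ∎

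### 5.5. Identification of the limit

**Proposition 14.** *Let $B\subset\mathbb R^n$ be a ball and $\varepsilon_j\to0$. Let $u_j\in H^{2s}(B;\mathbb R^L)$ satisfy $|u_j|\le M$ and*
$$(-\Delta)^su_j+\varepsilon_j^{-2s}\nabla F(u_j)=f_j,\qquad\sup_j\int_B\big(e_j+|f_j|^2\big)<\infty.$$
*If $u_j\rightharpoonup u$ in $H^s(B)$ and $f_j\rightharpoonup f$ in $L^2(B)$, then $u\in N$ a.e. and*
$$\sigma(\varphi):=\int_Bf\cdot P(u)\varphi-\nabla^su\cdot\nabla^s\big(P(u)\varphi\big)=0\qquad\text{for all }\varphi\in C_c^\infty(B;\mathbb R^L).$$

*Proof.* Clearly $F(u)=0$. Fix a ball $O\Subset B$. Multiply $u_j$ by a cutoff which equals $1$ near $\overline O$, redefine $f_j$ outside $O$ by (5.2), and put $h_j=|f_j|^2$. The resulting tuples are admissible, and we are in case (A) on $O$, with $w=u$.

We first show that $\sigma$ is a measure which is absolutely continuous with respect to $\mu$. Put $P_j=D\Pi(u_j)$. Then $P_j\rightharpoonup P(u)$ in $H^s(O)$, and the convergence is strong in $H^{s-1}(O)$. Testing the equation with $P_j\varphi$, where $\varphi\in C_c^\infty(O)$, we get
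$$\sigma(\varphi)=\lim_j\int\nabla^s(u_j-u)\cdot(\nabla^sP_j)\varphi+\varepsilon_j^{-2s}P_j\nabla F(u_j)\cdot\varphi.$$
Since $|P_j\nabla F(u_j)|\lesssim F(u_j)$, this gives $|\sigma(\varphi)|\le C(\|\varphi\|_{L^2(\mu)}+\|\varphi\|_{L^1(\mu)})$, as required.

Next, put $\bar\mu=\mu+\nu+(|\nabla^su|^2+|\nabla u|^{2s})\,dx$. By Proposition 13, Lemma 11(c) applies with $c_0=\tau$. By Hölder's inequality, $D(x,r)\ge\tau$ with $r\le1$ implies $\bar\mu(\overline{B_r(x)})\ge cr^d$. Therefore $\mu$, and with it $\sigma$, is concentrated on the union of the compact sets
$$\Sigma_i=\big\{x\in O:\operatorname{dist}(x,\partial O)\ge2^{1-i},\ \bar\mu(\overline{B_r(x)})\ge cr^d\text{ for all dyadic }r\le2^{-i}\big\}.$$

A packing argument gives $|\Sigma_i+B_{3r}|\le C_ir^{2s}$ for small $r$. Let $\chi_r$ be the mollification at scale $r$ of the indicator function of $\Sigma_i+B_{2r}$. Then $\chi_r=1$ on $\Sigma_i$, and $\chi_r$ is bounded in $H^s\cap L^\infty$. Hence $P(u)\chi_r\varphi$ is bounded in $H^s$ and supported in sets whose measure tends to zero. By the definition of $\sigma$, we have $\sigma(\chi_r\varphi)\to0$.

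By dominated convergence, the same quantity tends to $\int_{\Sigma_i}\varphi\cdot d\sigma$. Thus $\sigma$ vanishes on each $\Sigma_i$, and therefore in $O$. ∎

*Proof of Theorem 4.* In view of Lemma 7, only (2.2) remains to be shown. By a partition of unity, we may assume that $\varphi$ is supported in $B\times(0,T)$, where $B\Subset\Omega$ is a Euclidean ball. Put
$$b_k(t)=\int_Bf_k(t)\cdot P(m(t))\varphi(t)-\nabla^sm(t)\cdot\nabla^s\big(P(m(t))\varphi(t)\big).$$
By (2.3) and (3.3), $|b_k(t)|\le C(1+\|f_k(t)\|_{L^2})$.

Fix $R\ge1$ and $t\in(0,T)$, and consider any subsequence along which $\|f_k(t)\|_{L^2}\le R$. By Lemmas 5–7, Proposition 14 applies to a further subsequence of $u_k^+(t)$, whose limit is $m(t)$. Consequently,
$$b_k(t)\,1_{\{\|f_k(t)\|_{L^2}\le R\}}\to0\qquad\text{for every }t.$$
Since $f_k$ is bounded in $L^2(\Omega\times(0,T))$, the remaining times contribute at most $C/R$ to $\int_0^T|b_k|$. By dominated convergence, $\limsup_k\int_0^T|b_k|\le C/R$. As $R$ is arbitrary, $b_k\to0$ in $L^1(0,T)$.

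Finally, $f_k\rightharpoonup-A(m)m_t$, and this field is tangent to $N$ at $m$. Passing to the limit in $\int_0^Tb_k$ gives (2.2). ∎

**Remark.** We close with two comments on the scope of the result.

1. The assumption $s\ge2$ makes $\nabla u$ a term of lower order in $\Theta$, and it yields the gain $r^{2s-2}$ under rescaling. For $s=1$ and $A=I$, existence goes back to [CS].
2. Theorem 4 concerns flat domains and a scheme which is continuous in space. It asserts neither uniqueness nor partial regularity of $m$.
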